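\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rapid decay and quasi-isometry]
{Rapid decay is not a quasi-isometry invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two finitely presented groups with isomorphic Cayley graphs, exactly one of which has the rapid decay property. The first is Stallings' group and the second contains the lamplighter group. Such pairs exist among groups of type $F_n$ for every $n$. It follows also that rapid decay does not pass from a locally compact group to its cocompact lattices. The proof reads rapid decay off the atoms of a weighted orbit space.
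\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The rapid decay property, or property RD, compares the operator norm and the $\ell^2$ norm on a group algebra. It has applications to the Novikov and Baum--Connes conjectures and to random walks. Surveys of the subject have been written by Chatterji \cite{Ch} and Sapir \cite{Sa}.

A finitely generated group $G$ has \emph{property RD} if there are constants $C$ and $d$ such that
\begin{equation}\label{eq:RD}
\|\lambda(f)\| \le C r^d \|f\|_2
\end{equation}
for every $r \ge 1$ and every function $f$ supported in the ball $B_r$ of a word metric. Here $\lambda$ is the regular representation. The same definition applies to compactly generated unimodular groups. Haagerup \cite{H} proved \eqref{eq:RD} for free groups, and Jolissaint \cite{J} developed the general theory.

In this paper, we answer the question of whether property RD is a quasi-isometry invariant (see \cite{Ch,Sa}). The question is natural because the property is usually proved by studying the shape of triangles in a space on which the group acts \cite{RRS,L,CR,Sa}. It is also related to Valette's conjecture \cite{V} that cocompact lattices in semisimple Lie groups have property RD. The ambient Lie groups have the property \cite{CPS}, and the property passes from a cocompact lattice to the ambient group \cite{J}. A general converse of the latter fact would therefore prove the conjecture. We show that quasi-isometry invariance and this converse both fail.

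Let $k,q \ge 2$, let $F$ be a free group of rank $q$, and let $h : F^k \to \Z$ be the homomorphism sending each basis element of each factor to $1$. The \emph{Stallings--Bieri group} is
\[
\Lambda = \Lambda_{k,q} := \Ker h .
\]
It is of type $F_{k-1}$ \cite{St,Bi,BB}, so it is finitely presented for $k \ge 3$. The group $\Lambda_{3,2}$ is Stallings' group. Our first main result is the following.

\begin{thm}\label{thm:main1}
Let $k \ge 2$ and let $q \ge k-1$ be a prime power. There is a group $\Gamma = \Gamma_{k,q}$ of type $F_{k-1}$ such that
\begin{enumerate}
\item $\Gamma$ and $\Lambda$ have isomorphic Cayley graphs with respect to suitable finite generating sets,
\item $\Gamma$ contains the lamplighter group $\F_q \wr \Z$,
\item $\Lambda$ has property RD and $\Gamma$ does not.
\end{enumerate}
In particular, for every $n$, property RD is not a quasi-isometry invariant among groups of type $F_n$.
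\end{thm}

\begin{cor}\label{cor:lattice}
There is a compactly generated unimodular locally compact group with property RD that has two finitely presented cocompact lattices, exactly one of which has property RD.
\end{cor}

Our weighted spaces have a parallel in the coarse geometry of metric measure spaces of Okuda and Shioya \cite{OS}. They compare weighted spaces by couplings of measures instead of maps, so that one atom may be split into many. Among their examples is the rooted binary tree in which a vertex of depth $n$ has mass $2^{-n}$. Every level of this tree has mass one, as for the counting measure on a ray, but the atoms are exponentially small. We show that property RD detects this difference, whereas a Cayley graph need not.

To be precise, let $T$ be the Cayley tree of $F$, with each edge directed so that the height increases. Let $\cG$ be the group of $k$-tuples of direction-preserving automorphisms of $T$ that preserve $h : T^k \to \Z$. We call a subgroup $G$ of $\cG$ \emph{regular} if it acts simply transitively on $X := h^{-1}(0)$. All regular subgroups share one Cayley graph, with vertex set $X$, and $\Lambda$ is one of them. We give the orbit space $G \backslash T^k$ the measure
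\[
\mu_G(Gz) := \frac{1}{|G_z|},
\]
where $G_z$ is the stabilizer of the vertex $z$. Let $a_G(r)$ be the smallest mass of an orbit $Gz$ with $|h(z)| \le r$. Our second main result is a criterion in terms of this measure.

\begin{thm}\label{thm:main2}
Let $G$ be a regular subgroup of $\cG$. Then every level of $G \backslash T^k$ has total mass one. Moreover, $G$ has property RD if and only if $1/a_G(r)$ is bounded by a polynomial in $r$.
\end{thm}

For $\Lambda$, each level is a single atom. For $\Gamma$, level $n$ consists of $q^{|n|}$ atoms of mass $q^{-|n|}$.

Using a version of the transport operator of \cite{OS}, we also prove a positive result for arbitrary finitely generated groups. Property RD is preserved by invariant couplings whose disintegrations have logarithmic entropy (Theorem \ref{thm:transport}).

The closest earlier results on property RD are those of Chatterji--Ruane \cite{CR} and Sapir \cite{Sa}. They cover proper actions on finite-dimensional CAT(0) cube complexes with stabilizers of bounded order. The sufficiency in Theorem \ref{thm:main2} is a weighted form of their argument, which goes back to \cite{RRS,L}. Failures of quasi-isometry invariance are known for other properties, such as virtual solvability \cite{Dy} and the Haagerup property \cite{Ca}. To our knowledge, none was known for property RD, even among infinitely presented groups.

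Section \ref{sec:examples} contains a further counterexample in which both groups are torsion-free. None of our examples is of type $F_\infty$, and we do not decide Valette's conjecture.

\medskip\noindent
{\bf Idea of proof.}
We start from an affine group over $\F_q(t)$ of the kind introduced by Baumslag \cite{Ba}. As in the work of Bartholdi--Neuhauser--Woess \cite{BNW}, it acts on a product of $k$ trees, simply transitively on one level. Its stabilizers grow exponentially with the height, as we want. However, in these trees each vertex has $q$ incoming edges and only one outgoing edge. As a result, the total mass of a level is not constant.

To correct the mass, we glue each tree along the height function to a tree with the opposite imbalance. The result is a Diestel--Leader graph \cite{DL}, in which each vertex has $q$ incoming and $q$ outgoing edges. A doubled affine group acts on the product of these $k$ graphs. Its stabilizers are still large, but now each level has mass one.

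The universal cover of each of these graphs is the directed tree $T$. Passing to the group of all lifts changes neither the orbit space nor the stabilizers. It turns the level set into the Cayley graph of $\Lambda$. This group of lifts is $\Gamma$.

\medskip\noindent
{\bf Organization of the paper.}
Section \ref{sec:prelim} collects facts on property RD and mass transport.
In Section \ref{sec:orbit}, we study weighted orbit spaces and prove Theorem \ref{thm:main2}.
In Section \ref{sec:split}, we construct $\Gamma$ and prove Theorem \ref{thm:main1} and Corollary \ref{cor:lattice}.
Section \ref{sec:transport} treats the transport operator, and Section \ref{sec:examples} gives two examples.
Section \ref{sec:appendix} supplies the proofs of two standard lemmas.

\section{Preliminaries}\label{sec:prelim}

In this section, we record the general facts that are needed later. All radii are positive integers.

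We use three results of Jolissaint \cite{J}. Property RD passes to finitely generated subgroups. It passes to direct products. A finitely generated amenable group has property RD if and only if it has polynomial growth.

\begin{defn}[Triangle constant]
For a group $G$ with a word metric, we set
\[
R_G(r) := \sup \sum_{g_1g_2g_3=1} f_1(g_1)f_2(g_2)f_3(g_3),
\]
where the supremum is over nonnegative functions $f_1,f_2,f_3$ supported in $B_r$ with $\|f_i\|_2 \le 1$.
\end{defn}

The next two lemmas are proved in Section \ref{sec:appendix}. The second is a special case of a result of \cite{J}.

\begin{lem}\label{lem:triangle}
A finitely generated group $G$ has property RD if and only if $R_G$ is bounded by a polynomial.
\end{lem}

\begin{lem}\label{lem:ambient}
Let $\mathcal H$ be a locally compact group, $U$ a compact open subgroup, and $G$ a finitely generated subgroup with $\mathcal H = GU$ and $G \cap U = \{1\}$. If $G$ has property RD, then $\mathcal H$ is compactly generated, unimodular and has property RD.
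\end{lem}

Weighting an orbit by the inverse order of its stabilizer is customary in the theory of tree lattices \cite{BL}. It leads to the following form of the mass transport principle (cf.~\cite{BLPS}).

\begin{lem}\label{lem:mtp}
Let a countable group $G$ act simply transitively on a set $X$ with base point $o$, and with finite stabilizers on a countable set $Z$. If $\Phi : X \times Z \to [0,\infty]$ is invariant under the diagonal action, then
\[
\sum_{z \in Z} \Phi(o,z) = \sum_{Gz \in G\backslash Z} \frac{1}{|G_z|} \sum_{x \in X} \Phi(x,z).
\]
\end{lem}

\begin{proof}
For each $z \in Z$,
\[
\sum_{x \in X}\Phi(x,z) = \sum_{g \in G}\Phi(o,g^{-1}z) = |G_z| \sum_{z' \in Gz}\Phi(o,z').
\]
Divide by $|G_z|$ and sum over the orbits.
\end{proof}

\section{Weighted Orbit Spaces}\label{sec:orbit}

In this section, we describe the common Cayley graph of the regular subgroups and prove Theorem \ref{thm:main2}.

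The tree $T$ has vertex set $F$ and a directed edge from $x$ to $xc$ for each basis element $c$. Thus every vertex has $q$ incoming and $q$ outgoing edges. The \emph{height} of a vertex is its exponent sum, and $h : T^k \to \Z$ is the sum of the heights of the coordinates. Let $\Aut^+(T)$ be the group of direction-preserving automorphisms of $T$. Each of its elements shifts the height by a constant. The group $\cG$ is the closed subgroup of $\Aut^+(T)^k$ on which the $k$ shifts add up to zero.

We write $T^k$ for the vertex set of the product, $d_1$ for its $\ell^1$ metric, and $o := (1,\dots,1)$.

\begin{defn}[Level graph]
Two points of $X = h^{-1}(0)$ are \emph{adjacent} if one is obtained from the other by moving one coordinate forward along an edge and a different coordinate backward along an edge. We denote the graph metric by $d_X$.
\end{defn}

The graph $X$ is locally finite, and $\cG$ acts on it by automorphisms.

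\begin{lem}\label{lem:dist}
For $x,y \in X$, we have $\frac12 d_1(x,y) \le d_X(x,y) \le 2d_1(x,y)$. In particular, $X$ is connected.
\end{lem}

\begin{proof}
Adjacent points are at $d_1$-distance two, which gives the first inequality.

For the second, put $s := \sum_{i<k} d_T(x_i,y_i)$. Move the first $k-1$ coordinates of $x$ to those of $y$ along geodesics, one edge at a time. Compensate each change of height by moving the last coordinate along a fixed bi-infinite directed line through $x_k$. This takes $s$ steps.

The last coordinate now has the same height as $y_k$, and its distance from $y_k$ is at most $s + d_T(x_k,y_k) = d_1(x,y)$. Move it to $y_k$ along a geodesic, compensating with the first coordinate along a fixed directed line through $y_1$. The net change of height is zero, so the first coordinate ends at $y_1$. We have used at most $2d_1(x,y)$ steps.
\end{proof}

Let $G$ be a regular subgroup of $\cG$. By Lemma \ref{lem:dist}, the finite set of $g \in G$ with $go$ adjacent to $o$ generates $G$. The map $g \mapsto go$ is an isomorphism from the corresponding Cayley graph onto $X$. We always use this word metric on $G$.

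For $z \in T^k$, the stabilizer $G_z$ acts freely on the set of points of $X$ nearest to $z$. This set is finite and nonempty, so $G_z$ is finite and $\mu_G$ is well defined. The set lies in the ball of radius $|h(z)|$ about $z$. Hence $|G_z|$ is bounded on each level, and $a_G(r) > 0$.

\begin{prop}\label{prop:mass}
For every regular subgroup $G$, the map $h : G\backslash T^k \to \Z$ pushes $\mu_G$ forward to the counting measure.
\end{prop}

\begin{proof}
Let $n \ge 0$. Let $\Phi(x,z)$ be the number of paths of length $n$ from $x \in X$ to $z \in T^k$ in which every step moves one coordinate forward. Then $\sum_z \Phi(o,z) = (kq)^n$. The sum $\sum_x \Phi(x,z)$ equals $(kq)^n$ if $h(z) = n$, and is zero otherwise. By Lemma \ref{lem:mtp}, level $n$ has mass one. For level $-n$, use backward steps.
\end{proof}

The next proposition shows that the triangle constant depends on the individual atoms.

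\begin{prop}\label{prop:two-sided}
For every regular subgroup $G$ and every $r \ge 1$,
\[
R_G(4r) \ge a_G(r)^{-1/2}
\qquad\text{and}\qquad
R_G(r) \le (2r+1)^{3k/2}\, a_G(r)^{-1/2}.
\]
\end{prop}

\begin{proof}
We first prove the lower bound. Choose $z$ with $|h(z)| \le r$ and $|G_z| = 1/a_G(r)$. Some point of $X$ lies within distance $r$ of $z$. After translating $z$ by an element of $G$, we may assume that this point is $o$. For $g \in G_z$ we then have $d_1(o,go) \le 2r$, so $G_z \subset B_{4r}$ by Lemma \ref{lem:dist}. Taking each $f_i$ to be $|G_z|^{-1/2}$ times the indicator function of $G_z$ gives $R_G(4r) \ge |G_z|^{1/2}$.

We next prove the upper bound. Identify $G$ with $X$. For $x,y \in X$, let $I(x,y) \subset T^k$ be the product of the geodesic segments $[x_i,y_i]$. If $d_X(x,y) \le r$, then $d_1(x,y) \le 2r$. In this case $I(x,y)$ has at most $N := (2r+1)^k$ points. Each of them is within distance $r$ of $x$ or of $y$, and so satisfies $|h| \le r$.

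Let $f_1,f_2,f_3$ be as in the definition of $R_G(r)$. For $z \in T^k$, define matrices indexed by $X \times X$ by
\[
A_i^z(x,y) :=
\begin{cases}
f_i(x^{-1}y) & \text{if $z \in I(x,y)$},\\
0 & \text{otherwise}.
\end{cases}
\]
They have finitely many nonzero entries, they vanish unless $|h(z)| \le r$, and $A_i^{gz}(gx,gy) = A_i^z(x,y)$ for $g \in G$.

Apply Lemma \ref{lem:mtp} to $\Phi(x,z) := \sum_y A_i^z(x,y)^2$. This gives
\begin{equation}\label{eq:HS}
\sum_{Gz} \mu_G(Gz)\,\|A_i^z\|_{\HS}^2 = \sum_{y} f_i(y)^2\,|I(o,y)| \le N,
\end{equation}
where $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. In particular,
\begin{equation}\label{eq:atom}
\|A_3^z\|_{\HS} \le (N/a_G(r))^{1/2} \qquad\text{for every $z$.}
\end{equation}

For any $x,y,w \in X$, the sets $I(x,y)$, $I(y,w)$ and $I(w,x)$ have exactly one common point, the coordinatewise median. Hence Lemma \ref{lem:mtp}, applied to $\Phi(x,z) := (A_1^zA_2^zA_3^z)(x,x)$, gives
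\begin{align*}
\sum_{g_1g_2g_3=1} f_1(g_1)f_2(g_2)f_3(g_3)
&= \sum_{Gz} \mu_G(Gz) \tr(A_1^zA_2^zA_3^z)\\
&\le \sum_{Gz} \mu_G(Gz)\,\|A_1^z\|_{\HS}\|A_2^z\|_{\HS}\|A_3^z\|_{\HS}.
\end{align*}
By \eqref{eq:atom}, the Cauchy--Schwarz inequality and \eqref{eq:HS}, the last sum is at most $N^{3/2}a_G(r)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The first assertion is Proposition \ref{prop:mass}. The second follows from Proposition \ref{prop:two-sided} and Lemma \ref{lem:triangle}.
\end{proof}

\section{Splitting of Atoms}\label{sec:split}

In this section, we construct a regular subgroup with exponentially small atoms. Fix $k \ge 2$ and a prime power $q \ge k-1$.

\subsection{An Action on a Product of Graphs}
Let $K := \F_q(t)$ and choose distinct elements $\alpha_1,\dots,\alpha_{k-1}$ of $\F_q$. For $i<k$, let $v_i$ be the order of vanishing at $\alpha_i$. Let $v_k := -\deg$ be the order of vanishing at infinity. For $n \in \Z$, define additive subgroups of $K$ by
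\begin{align*}
O_i(n) &:= \{\,x \in K \mid v_i(x) \ge -n\,\} \qquad (i<k),\\
O_k(n) &:= \{\,x \in K \mid v_k(x) \ge 1-n\,\}.
\end{align*}
For each $i$, the group $O_i(n)$ has index $q$ in $O_i(n+1)$, and $\bigcup_n O_i(n) = K$. We also have $aO_i(n) = O_i(n - v_i(a))$ for $a \in K^\times$.

Put
\[
M := \F_q\bigl[t,(t-\alpha_1)^{-1},\dots,(t-\alpha_{k-1})^{-1}\bigr],
\]
and let $A \subset M^\times$ be the group generated by $t-\alpha_1,\dots,t-\alpha_{k-1}$. The map
\begin{equation}\label{eq:units}
(v_1,\dots,v_k) : A \longrightarrow \{\,(n_1,\dots,n_k) \in \Z^k \mid n_1+\dots+n_k = 0\,\}
\end{equation}
is an isomorphism, because it sends $t-\alpha_i$ to $e_i - e_k$. For $n \in \Z$, consider the diagonal map
\[
\psi_n : M \longrightarrow K/O_1(n) \oplus \bigoplus_{i=2}^k K/O_i(0).
\]

\begin{lem}\label{lem:psi}
Let $n \ge 0$. Then $\psi_n$ is surjective with kernel of order $q^n$, and $\psi_{-n}$ is injective with cokernel of order $q^n$.
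\end{lem}

\begin{proof}
By partial fractions,
\[
M = \Bigl(\bigoplus_{i<k} (t-\alpha_i)^{-1}\F_q[(t-\alpha_i)^{-1}]\Bigr) \oplus \F_q[t].
\]
The $i$-th of these $k$ summands maps isomorphically onto $K/O_i(0)$ and is contained in $O_j(0)$ for $j \ne i$. Hence $\psi_0$ is bijective.

The map $\psi_n$ is $\psi_0$ followed by a surjection whose kernel has order $q^n$. Likewise, $\psi_0$ is $\psi_{-n}$ followed by a surjection whose kernel has order $q^n$. Both assertions follow.
\end{proof}

The cosets of the groups $O_i(n)$, $n \in \Z$, form a tree under inclusion. We glue two copies of it with opposite heights.

\begin{defn}[Diestel--Leader graph]
The directed graph $D_i$ has vertices
\[
(n,\xi,\eta), \qquad n \in \Z,\quad \xi \in K/O_i(n),\quad \eta \in K/O_i(-n).
\]
There is an edge from $(n,\xi,\eta)$ to $(n+1,\xi',\eta')$ whenever $\xi \subset \xi'$ and $\eta \supset \eta'$. We call $n$ the \emph{height} of $(n,\xi,\eta)$.
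\end{defn}

\begin{lem}\label{lem:DL}
The graph $D_i$ is connected, and each vertex has $q$ incoming and $q$ outgoing edges.
\end{lem}

\begin{proof}
Along an outgoing edge, $\xi'$ is determined and there are $q$ choices of $\eta'$. Along an incoming edge, the roles of the two cosets are exchanged.

From any vertex, move forward until the first coset contains $0$. Then move backward, keeping $0$ in the first coset, until the second coset contains $0$. We arrive on the line $\{(n,O_i(n),O_i(-n))\}_{n \in \Z}$, which is connected.
\end{proof}

Let $Q := (M \times M) \rtimes A$, where $a \in A$ acts by $(m,m') \mapsto (am,a^{-1}m')$. The formula
\begin{equation}\label{eq:action}
(m,m',a)\cdot(n,\xi,\eta) := \bigl(n - v_i(a),\ a\xi + m,\ a^{-1}\eta + m'\bigr)
\end{equation}
defines an action of $Q$ on $D_i$ by direction-preserving automorphisms. Let $D$ be the product of the vertex sets of $D_1,\dots,D_k$. By \eqref{eq:units}, the diagonal action of $Q$ on $D$ preserves the sum of the heights. We call this sum the \emph{level}.

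\begin{prop}\label{prop:Q}
For every $n \in \Z$, the group $Q$ has $q^{|n|}$ orbits on level $n$ of $D$, and each point of that level has a stabilizer of order $q^{|n|}$. In particular, $Q$ acts simply transitively on level $0$.
\end{prop}

\begin{proof}
Let $S$ be the set of points of $D$ whose coordinates have heights $(n,0,\dots,0)$. By \eqref{eq:units}, every orbit on level $n$ meets $S$. Also by \eqref{eq:units}, an element $(m,m',a)$ sends a point of $S$ into $S$ if and only if $a=1$. It therefore suffices to consider the action of $M \times M$ on $S$.

The set $S$ is the product of the targets of $\psi_n$ and $\psi_{-n}$, and $(m,m')$ acts on it as the translation by $(\psi_n(m),\psi_{-n}(m'))$. Thus every stabilizer is $\Ker\psi_n \times \Ker\psi_{-n}$, and the set of orbits is $\Coker\psi_n \times \Coker\psi_{-n}$. Both have $q^{|n|}$ elements by Lemma \ref{lem:psi}.
\end{proof}

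\subsection{Lifting to a Product of Trees}
By Lemma \ref{lem:DL}, the universal cover of $D_i$ is a directed tree with $q$ incoming and $q$ outgoing edges at each vertex. It is therefore isomorphic to $T$. Fix direction-preserving covering maps $p_i : T \to D_i$ with $p_i(1) = (0,O_i(0),O_i(0))$. They preserve heights. Let $p : T^k \to D$ be their product.

\begin{defn}[The group $\Gamma$]
Let $\Gamma$ be the group of all $(g_1,\dots,g_k) \in \Aut^+(T)^k$ for which there is $\theta \in Q$ with $p_i \circ g_i = \theta \circ p_i$ for every $i$.
\end{defn}

Since $Q$ preserves levels, $\Gamma$ is contained in $\cG$. The element $\theta$ is unique, because $Q$ acts faithfully on $D$ by Proposition \ref{prop:Q}. Every automorphism of a connected graph lifts to the universal cover. Hence we have an exact sequence
\begin{equation}\label{eq:exact}
1 \longrightarrow \Pi_1 \times \dots \times \Pi_k \longrightarrow \Gamma \longrightarrow Q \longrightarrow 1,
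\end{equation}
where $\Pi_i$ is the deck group of $p_i$.

\begin{prop}\label{prop:Gamma}
The group $\Gamma$ is a regular subgroup of $\cG$. Level $n$ of $\Gamma\backslash T^k$ consists of $q^{|n|}$ atoms, each of mass $q^{-|n|}$.
\end{prop}

\begin{proof}
The kernel in \eqref{eq:exact} acts simply transitively on each fiber of $p$. Consequently, $p$ induces a bijection $\Gamma\backslash T^k \to Q\backslash D$. For the same reason, the homomorphism $\Gamma_z \to Q_{p(z)}$ is bijective for every $z \in T^k$. Now apply Proposition \ref{prop:Q}.
\end{proof}

\begin{prop}\label{prop:lamp}
The group $M \rtimes A$ embeds in $\Gamma$.
\end{prop}

\begin{proof}
Let $E_i$ be the subgraph of $D_i$ spanned by the vertices $(n,\xi,O_i(-n))$. Each of these vertices has exactly one outgoing edge in $E_i$. Any two forward rays in $E_i$ merge, so $E_i$ is connected. It has no cycle, since a lowest vertex of a cycle would have two outgoing edges. Thus $E_i$ is a tree.

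It follows that $\Pi_i$ permutes the components of $p_i^{-1}(E_i)$ simply transitively. Fix one component $\tilde E_i$. By \eqref{eq:action}, the subgroup
\[
P := \{\,(m,0,a) \mid m \in M,\ a \in A\,\} \cong M \rtimes A
\]
of $Q$ preserves $E_i$. Hence each element of $P$ has exactly one lift to $\Gamma$ that preserves $\tilde E_i$ for every $i$. By uniqueness, these lifts form a subgroup of $\Gamma$ isomorphic to $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
The group $\Lambda$ acts freely on $T^k = F^k$ by left multiplication, and transitively on each level. So $\Lambda$ is regular and $a_\Lambda(r) = 1$. By Proposition \ref{prop:Gamma}, $\Gamma$ is regular and $a_\Gamma(r) = q^{-r}$. Both groups have $X$ as a Cayley graph, which proves (1).

Put $s := t-\alpha_1$. The subgroup $\F_q[s,s^{-1}] \rtimes \langle s \rangle$ of $M \rtimes A$ is isomorphic to $\F_q \wr \Z$. Thus (2) follows from Proposition \ref{prop:lamp}.

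Proposition \ref{prop:two-sided} gives
\begin{equation}\label{eq:final}
R_\Lambda(r) \le (2r+1)^{3k/2}, \qquad R_\Gamma(4r) \ge q^{r/2}.
\end{equation}
Together with Lemma \ref{lem:triangle}, this proves (3).

Finally, $\Lambda$ is of type $F_{k-1}$ \cite{BB}, and being of type $F_{k-1}$ is a quasi-isometry invariant \cite{A}. Hence $\Gamma$ is of type $F_{k-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
Take $k=3$ and $q=2$. The stabilizer $U$ of $o$ in $\cG$ is compact and open. Every regular subgroup $G$ satisfies $\cG = GU$ and $G \cap U = \{1\}$, so it is a cocompact lattice in $\cG$. Lemma \ref{lem:ambient}, applied to $\Lambda$, shows that $\cG$ has the stated properties. The two lattices are $\Lambda$ and $\Gamma$.
\end{proof}

\begin{rem}
For $q=2$, the nonnegative levels of $\Gamma\backslash T^k$ carry the measure of the weighted binary tree in \cite{OS}, while $\Lambda\backslash T^k$ is $\Z$ with the counting measure. The graph of $h$ supports a coupling of $\mu_\Gamma$ and $\mu_\Lambda$ that splits the atom $n$ into $q^{|n|}$ equal parts. The number of parts is unbounded, so this coupling is not a measured coarse correspondence in the sense of \cite{OS}.
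\end{rem}

\section{Transport Operator}\label{sec:transport}

In this section, we show that property RD is preserved when a coupling spreads each atom over essentially polynomially many points. Let $G$ and $G'$ be arbitrary finitely generated groups. The following notion is modeled on \cite{Sh,Mo}.

\begin{defn}[Invariant random embedding]
Let $C$ be a positive integer. An \emph{invariant random embedding} of $G$ in $G'$ is a random injective $C$-Lipschitz map $\varphi : G \to G'$ with $\varphi(1)=1$, such that $\varphi(x)^{-1}\varphi(xg)$ has the same law as $\varphi(g)$ for all $x,g \in G$.
\end{defn}

Given such an embedding, define a measure on $G \times G'$ by
\[
\sigma(g,g') := \mathbb{P}(\varphi(g) = g').
\]
Its first marginal is the counting measure. By injectivity, its second marginal is at most the counting measure. If $\varphi$ is almost surely bijective, then $\sigma$ is a coupling of the two counting measures.

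The disintegration of $\sigma$ over $G$ consists of the probability measures $\sigma_g := \sigma(g,\cdot)$. Let $H(r)$ be the largest Shannon entropy of $\sigma_g$ for $g \in B_r$, computed with natural logarithms. As in \cite{OS}, the \emph{transport operator} is
\[
\sigma_\sharp f := \sum_{g \in G} f(g)\,\sigma_g .
\]

\begin{lem}\label{lem:contraction}
If $f \ge 0$ is supported in $B_r$, then $\sigma_\sharp f$ is supported in $B_{Cr}$ and $\|\sigma_\sharp f\|_2 \le \|f\|_2$.
\end{lem}

\begin{proof}
The statement on supports follows from the Lipschitz bound. Since $\sum_g \sigma(g,g') \le 1$, the Cauchy--Schwarz inequality gives $\sigma_\sharp f(g')^2 \le \sum_g f(g)^2\sigma(g,g')$. Now sum over $g'$.
\end{proof}

\begin{thm}\label{thm:transport}
For every invariant random embedding of $G$ in $G'$,
\[
R_G(r) \le 2e^{18H(r)} R_{G'}(Cr).
\]
In particular, if $G'$ has property RD and $H(r) = O(\log r)$, then $G$ has property RD.
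\end{thm}

\begin{proof}
Put $N := e^{6H(r)}$. For $g \in B_r$, the nonnegative random variable $-\log\sigma_g(\varphi(g))$ has mean at most $H(r)$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\mathbb{P}\bigl(\sigma_g(\varphi(g)) < 1/N\bigr) \le 1/6.
\end{equation}

Let $f_1,f_2,f_3$ be as in the definition of $R_G(r)$. For $g_1,g_2,g_3 \in B_r$ with $g_1g_2g_3=1$, set
\[
g_1' := \varphi(g_1),\qquad g_2' := \varphi(g_1)^{-1}\varphi(g_1g_2),\qquad g_3' := \varphi(g_1g_2)^{-1}.
\]
Then $g_1'g_2'g_3'=1$, and $g_i'$ has law $\sigma_{g_i}$. By \eqref{eq:markov}, with probability at least $1/2$ we have $\sigma_{g_i}(g_i') \ge 1/N$ for all three indices. On this event, $f_i(g_i) \le N\sigma_\sharp f_i(g_i')$ for each $i$. Therefore
\[
f_1(g_1)f_2(g_2)f_3(g_3) \le 2N^3\,\mathbb{E}\bigl[\sigma_\sharp f_1(g_1')\,\sigma_\sharp f_2(g_2')\,\sigma_\sharp f_3(g_3')\bigr].
\]
For each fixed $\varphi$, the map $(g_1,g_2,g_3) \mapsto (g_1',g_2',g_3')$ is injective. Summing over all triples and using Lemma \ref{lem:contraction}, we obtain $R_G(r) \le 2N^3R_{G'}(Cr)$. The last assertion follows from Lemma \ref{lem:triangle}.
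\end{proof}

\section{Examples}\label{sec:examples}

In this section, we show that the entropy hypothesis in Theorem \ref{thm:transport} cannot be dropped, and that quasi-isometry invariance fails even without torsion.

\begin{ex}[A coupling of $\Gamma$ and $\Lambda$]
Let $u$ be a Haar-distributed element of the stabilizer $U$ of $o$ in $\cG$. Define $\varphi_u : \Gamma \to \Lambda$ by $\varphi_u(\gamma)o = u\gamma o$. This map is a bijective isometry with $\varphi_u(1)=1$.

Under the identification $U = \Lambda\backslash\cG$, the Haar measure of $U$ is invariant under the right action of the unimodular group $\cG$. Hence, for fixed $\gamma$, the element $u' := \varphi_u(\gamma)^{-1}u\gamma$ is again Haar-distributed in $U$. Since $\varphi_u(\gamma)^{-1}\varphi_u(\gamma\gamma') = \varphi_{u'}(\gamma')$, the map $\varphi_u$ is an invariant random embedding. Its disintegration $\sigma_\gamma$ is the uniform measure on the orbit $U\gamma o$.

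By \eqref{eq:final} and Theorem \ref{thm:transport}, this embedding satisfies $\liminf_{r\to\infty} H(r)/r > 0$. So does every other invariant random embedding of $\Gamma$ in $\Lambda$.
\end{ex}

\begin{ex}[Torsion-free groups]
We repeat the construction of Section \ref{sec:split} with $k=2$, $q=5$ and $K := \Q(\mathrm i)$. Let $v_1$ and $v_2$ be the valuations at the primes $2+\mathrm i$ and $2-\mathrm i$. Both have residue field $\F_5$. Set
\[
O_j(n) := \{\,x \mid v_j(x) \ge -n\,\},\qquad M := \Z[\mathrm i,1/5],\qquad b := \frac{2+\mathrm i}{2-\mathrm i},
\]
and $A := \langle b\rangle$. The map \eqref{eq:units} is again an isomorphism. By the Chinese remainder theorem, $\psi_0$ is surjective, and its kernel is $\Z[\mathrm i]$.

Define $D_1$, $D_2$ and $Q$ as before. The action of $Q$ on $D$ is faithful, because $\bigcap_n O_j(n) = \{0\}$. Let $\Gamma'$ be the group of lifts. The deck groups are free and $Q$ is torsion-free, so $\Gamma'$ is torsion-free by \eqref{eq:exact}. As in Propositions \ref{prop:Q} and \ref{prop:Gamma}, $\Gamma'$ acts transitively on $X$, and $\Gamma'_o$ maps isomorphically onto $\Z[\mathrm i]^2 \subset M \times M$.

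Since $|b|=1$, the group $Q$ acts isometrically on $\C^2$ by
\[
(m,m',a)\cdot(\zeta,\zeta') := (a\zeta+m,\ a^{-1}\zeta'+m').
\]
The stabilizer $\Gamma'_o$ acts there as a lattice of translations. Hence the diagonal action of $\Gamma'$ on $X \times \C^2$ is proper and cocompact. By the \v Svarc--Milnor lemma, $\Gamma'$ is finitely generated and quasi-isometric to $\Lambda_{2,5} \times \Z^4$. The latter group is torsion-free and has property RD.

The proof of Proposition \ref{prop:lamp} shows that $\Gamma'$ contains $M \rtimes A$. Consider its metabelian subgroup generated by $1 \in M$ and $b \in A$. The $2^n$ sums $\sum_{j=0}^{n-1}\varepsilon_jb^j$ with $\varepsilon_j \in \{0,1\}$ have word length at most $3n$. They are distinct, because $v_1(b^j)=j$. This subgroup is therefore amenable of exponential growth, and $\Gamma'$ does not have property RD.
\end{ex}

\section{Appendix}\label{sec:appendix}

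For completeness, we prove the two standard lemmas stated in Section \ref{sec:prelim}. We write $\check f(g) := f(g^{-1})$.

\begin{proof}[Proof of Lemma \ref{lem:triangle}]
The sum defining $R_G(r)$ equals $\langle f_1 * f_2, \check f_3\rangle$, which is at most $\|\lambda(f_1)\|$. So property RD gives a polynomial bound on $R_G$.

Conversely, assume that $R_G(r) \le Cr^d$ with $C \ge 1$ and $d \ge 0$. For nonnegative $f,f'$ supported in $B_r$, the definition of $R_G$ gives
\[
\|f*f'\|_2 \le R_G(2r)\|f\|_2\|f'\|_2 .
\]
Let $f \ge 0$ be supported in $B_r$ with $\|f\|_2=1$. Put $w_0 := \check f * f$ and $w_{j+1} := w_j * w_j$. Then $w_j$ is supported in $B_{2^{j+1}r}$. By induction,
\[
\|w_j\|_2^{2^{-j}} \le \prod_{i=0}^{j} R_G(2^{i+1}r)^{2^{-i}} \le C^2(4r)^{2d}.
\]
The canonical trace of the reduced group $C^*$-algebra is faithful, so the left-hand side converges to $\|\lambda(w_0)\| = \|\lambda(f)\|^2$. Thus $\|\lambda(f)\| \le C(4r)^d$. The general case follows from $\|\lambda(f)\| \le \|\lambda(|f|)\|$.
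\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ambient}]
The group $G$ is a finitely generated cocompact lattice in $\mathcal H$. Hence $\mathcal H$ is compactly generated and unimodular, and the inclusion of $G$ is a quasi-isometry. Normalize the Haar measure so that $U$ has mass one.

Let $f \in L^2(\mathcal H)$ be supported in the ball of radius $r$. For $g \in G$, put
\[
\bar f(g) := \Bigl(\int_U\int_U |f(u^{-1}gu')|^2\,du\,du'\Bigr)^{1/2}.
\]
Then $\|\bar f\|_2 = \|f\|_2$, and $\bar f$ is supported in a ball of $G$ of radius $O(r)$.

By unimodularity, $\|\lambda(f)\|$ is the norm of the integral operator with kernel $f(x^{-1}y)$. Decompose $L^2(\mathcal H) = \bigoplus_{g \in G} L^2(gU)$. The $(g,g')$ block of this operator has Hilbert--Schmidt norm $\bar f(g^{-1}g')$. Therefore $\|\lambda(f)\| \le \|\lambda(\bar f)\|$, and property RD for $G$ gives the required bound.
\end{proof}

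\end{document}
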